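\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Additive energy of limit sets]{Additive energy of Fuchsian limit sets and explicit spectral gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
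The additive energy of a fractal counts near coincidences between sums of
its points. For limit sets of convex co-compact Fuchsian groups, Dyatlov and
Zahl improved the trivial bound by a small power and left the true exponent
open. We determine it, for every such group and any number of summands. It is
the smallest exponent that the dimension $\delta$ permits.

This gives an explicit essential spectral gap that depends only on $\delta$.
A convex co-compact hyperbolic surface has finitely many resonances in
$\Re s\geq\delta-\tau+\eps$, where $\tau=1/8$ if $\delta\geq1/2$ and
$\tau\geq\delta^2/3$ otherwise. The classical gaps are improved for all
$0<\delta<5/8$. No arithmetic or genericity assumption is made.

The main tools are Shmerkin's inverse theorem and the distortion that remains
when a small piece of the limit set is magnified by a similarity.
\end{abstract}

\maketitle

\section{Introduction}

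Let $\Lambda\subseteq\R$ be the limit set of a convex co-compact Fuchsian
group $\Gamma$, a Cantor set of dimension $0<\delta<1$ whose pieces are
M\"obius images of one another. A maximal $r$-separated subset
$A\subseteq\Lambda$ has about $r^{-\delta}$ points. Its \emph{additive energy}
of order $k$ is
\[
T_k(A,r):=\#\bigl\{(x,x')\in A^k\times A^k:
|x_1+\dots+x_k-x_1'-\dots-x_k'|\leq r\bigr\}.
\]
Some solutions are unavoidable. The diagonal $x=x'$ contributes about
$r^{-k\delta}$. All sums fall into $O(1/r)$ intervals of length $r$, so
Cauchy--Schwarz yields at least a constant times $r^{1-2k\delta}$. A
self-similar set can have many more solutions (Section \ref{sec:example}).
We prove that a limit set cannot:
\[
\lim_{r\to0}\frac{\log T_k(A,r)}{\log(1/r)}=e_k:=\max\{k\delta,\,2k\delta-1\}.
\]
The upper bound is uniform over all M\"obius images of $\Lambda$
(Theorem \ref{thm:energy}).

The question comes from scattering theory. The surface
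$M=\Gamma\backslash\mathbb H^2$ has an \emph{essential spectral gap} at
$s_0$ if it has only finitely many resonances with $\Re s\geq s_0+\eps$,
for every $\eps>0$. Classical results of Patterson, Sullivan, Lax and
Phillips give $s_0=\min\{\delta,1/2\}$, see \cite{Bor}. Jakobson and Naud
\cite{JN} conjecture $s_0=\delta/2$. We obtain $s_0=\delta-\tau(\delta)$ with
an elementary formula for $\tau$ (Theorem \ref{thm:gap}). For example,
every surface with $\delta=1/2$ has $s_0=3/8$. That is halfway from the
classical value to the conjectured one.

Dyatlov and Zahl \cite{DZ} introduced additive energy into this problem.
They proved $T_2(A,r)\leq Cr^{-3\delta+\beta_E}$ for some $\beta_E>0$, and
Cladek and Tao \cite{CT} improved the exponent. Both bounds apply to every
Ahlfors regular set, and both deteriorate with the regularity constant.
See \cite[Section 5]{Dy} for a discussion. Our theorem gives every
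$\beta_E<\min\{\delta,1-\delta\}$, and nothing above that value is possible.
The dimension \cite{HSh,Mo} and the absolute continuity \cite{ARW} of sums of
non-linear fractals have also been studied. Those properties concern typical
sums. They do not control the energy, which could be dominated by rare sums
with very many representations.

On the spectral side, Naud \cite{Na} obtained some $s_0<\delta$ for each
surface. Bourgain and Dyatlov \cite{BD17} made $\delta-s_0$ depend only on
$\delta$, through an inexplicit sum-product exponent. They also proved
$s_0<1/2$ for each surface \cite{BD18}. The explicit bounds of \cite{DJ18,JZ}
depend on the regularity constant of $\Lambda$. To our knowledge, the present
gap is the first one beyond the classical values that is an explicit function
of $\delta$ alone. We do not prove the Jakobson--Naud conjecture, and our
gap is not new for $\delta\geq5/8$.

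The starting point is an idea from Bohl's work on fractal curvatures
\cite{Bo}, closely related to Sullivan's limit geometries \cite{Su88}. Bohl
separates a long composition of conformal maps into a similarity and a
\emph{distortion}. The geometric quantity of interest is covariant under the
similarity. The distortion stays in a compact family and forgets the outer
maps of the composition exponentially fast. We use the same separation,
together with a complementary fact. For a Fuchsian group, the forgetting is
never complete: two pieces of size $r$ have distortions at distance at least
$cr$. So a sum with many representations produces many slightly different
copies of one measure, and their average is flatter than an extremal measure
can afford.

The rest of the strategy follows Shmerkin's work on $L^q$ dimensions
\cite{Sh}, whose inverse theorem is our one deep combinatorial input. Hochman
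and Solomyak \cite{HSo} linearized M\"obius perturbations for entropy.
Usuki \cite{Us} did so for $L^q$ norms and found that degenerate
configurations can obstruct flattening. In our problem the obstructions are
hypersurfaces. An induction on $k$ shows they cannot carry an excess of
energy. Each part of Section \ref{sec:proofs} begins with a description of
its role.

\section{Preliminaries}

\subsection{Limit sets and their magnifications}

\begin{assumption}\label{ass:model}
The group $\Gamma\subseteq\mathrm{PSL}_2(\R)$ is discrete, finitely generated
and non-elementary. Every element except the identity is hyperbolic. Its limit
set $\Lambda$ is not the whole circle, and $\infty\notin\Lambda$.
\end{assumption}

The last condition is a choice of coordinates. We recall three standard
properties, see \cite{Bor,Su79}. The group acts co-compactly on the convex
hull of $\Lambda$. The Patterson--Sullivan probability $\mu$ satisfies
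$\mu(B(x,r))\asymp r^\delta$ for $x\in\Lambda$, $r\leq1$. The surface has a
shortest closed geodesic, so there is $c_\Gamma>0$ with
\begin{equation}\label{eq:trace}
|\operatorname{tr}\gamma|\geq2+c_\Gamma,\qquad\gamma\in\Gamma\setminus\{1\}.
\end{equation}

Let $G:=\mathrm{PGL}_2(\R)$ act by M\"obius maps. There is a compact set
$\cK\subseteq G$ such that
\begin{equation}\label{eq:compact}
g\Lambda\cap[0,1]\neq\varnothing\ \text{ and }\ g\Lambda\not\subseteq(-1,2)
\quad\Longrightarrow\quad g\in\cK\Gamma.
\end{equation}
Indeed, a geodesic from $[0,1]$ to the complement of $(-1,2)$ passes within
bounded distance of $i$. Thus $g^{-1}i$ is within bounded distance of the
convex hull of $\Lambda$.

Dyadic intervals and cubes are half-open. Those of \emph{generation} $n$ have
side $2^{-n}$. Uniformly in $g\in G$,
\begin{equation}\label{eq:cover}
g\Lambda\cap[0,1]\text{ meets at most }C2^{\delta n}\text{ intervals of generation }n.
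\end{equation}
For $g\in\cK\Gamma$, this follows from the regularity of $\mu$, because $\cK$
acts by uniformly bi-Lipschitz maps of the circle. If $g\Lambda\subseteq(-1,2)$,
first expand it affinely until its extreme points are $0$ and $3$.

Write $u_t(y):=y+t$. Our \emph{distortions} are the maps
\begin{equation}\label{eq:psi}
\psi_{a,b}(y):=\frac{ay}{1-by},\quad a>0,\ b\in\R.\qquad\text{They satisfy}\quad
\psi_{a,b}\circ\psi_{a',b'}^{-1}=\psi_{a/a',\,(b-b')/a'}.
\end{equation}
The maps $u_s\psi_{a,b}$ with $(s,a,b)$ near $(0,1,0)$ form a neighborhood of
the identity in $G$.

\subsection{Additive energy}

Images of measures are written as $F\nu$. For a finite measure $\nu\geq0$ on
$\R$, set
\[
\|\nu\|_n^2:=\sum_{I\text{ of generation }n}\nu(I)^2.
\]
This is monotone in $\nu$, and $\|\cdot\|_n$ satisfies Minkowski's inequality.
For bounded $P\subseteq\R^k$, let $[P]_n$ be the counting measure on the lower
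corners of the cubes of generation $n$ that meet $P$. With
$\Sigma\by:=y_1+\dots+y_k$, define
\[
E_n(P):=\|\Sigma[P]_n\|_n^2.
\]
If $Q$ is a dyadic cube, $P^Q$ denotes the image of $P\cap Q$ under the
homothety that maps $Q$ onto $[0,1)^k$. A \emph{block} of order $k$ is a set
\[
Y=\prod_{i=1}^k\bigl(g_i\Lambda\cap[0,1)\bigr),\qquad g_i\in G.
\]
If $Q\subseteq[0,1)^k$, then $Y^Q$ is again a block. Put
\[
\cE_k(n):=\sup\{E_n(Y):Y\text{ is a block of order }k\}.
\]

Three elementary observations will be referred to as \emph{rounding}.
Moving all mass by $O(2^{-n})$ changes $\|\nu\|_n$ by a bounded factor.
The number $\|\nu\|_n^2$ is comparable to
$\nu\otimes\nu\{|t-t'|\leq C2^{-n}\}$ for fixed $C\geq1$.
A bi-Lipschitz map $H$ matches the cubes meeting $P$ with those meeting
$H(P)$, with bounded multiplicity and error $O(2^{-n})$.

We use the case $q=2$ of Shmerkin's inverse theorem, scaled to the integers.

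\begin{fact}[{\cite[Theorem 2.1]{Sh}}]\label{fact:inverse}
Given $\eps_1>0$ and $D_0$, there are $D\geq D_0$ and $\eps_2>0$ such that the
following holds for all large $\ell$. Let $\nu,\eta$ be probability measures on
$\Z/2^{\ell D}\Z$ with $\|\eta*\nu\|_{\ell^2}\geq2^{-\eps_2\ell D}\|\nu\|_{\ell^2}$.
Then there are a set $A\subseteq\operatorname{supp}\nu$, a translate of the
dyadic grid, and integers $R_0,\dots,R_{\ell-1}\geq1$ with these properties.
\begin{enumerate}
\item $\|\nu1_A\|_{\ell^2}\geq2^{-\eps_1\ell D}\|\nu\|_{\ell^2}$, and the masses
of the points of $A$ differ by at most a factor $2$.
\item Say that the grid intervals of length $2^{(\ell-j)D}$ have level $j$.
Each interval of level $j$ that meets $A$ contains exactly $R_j$ intervals of
level $j+1$ that meet $A$.
\item The set $\cS:=\{j:R_j\geq2^{(1-\eps_1)D}\}$ satisfies
$D|\cS|\geq\log_2\|\eta\|_{\ell^2}^{-2}-\eps_1\ell D$.
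\end{enumerate}
\end{fact}

\subsection{Resonances}

The resonances of $M$ are the poles of the meromorphic continuation of
$(-\Delta_M-s(1-s))^{-1}$ from $\Re s>1$. For a smooth function $\chi$ with
compact support in $\R^2\setminus\{x=y\}$, define
\[
\mathcal B_hf(x):=h^{-1/2}\int|x-y|^{2i/h}\chi(x,y)f(y)\,dy.
\]
Let $\Lambda(r)$ be the $r$-neighborhood of $\Lambda$.

\begin{fact}[{\cite[Definition 1.1, Theorem 3]{DZ}}]\label{fact:DZ}
Let $\beta>0$. Suppose that for every $\eps>0$ there is $\rho\in(0,1)$ such
that, for all $\chi$ and $C_1$,
\begin{equation}\label{eq:FUP}
\bigl\|1_{\Lambda(C_1h^\rho)}\,\mathcal B_h\,1_{\Lambda(C_1h^\rho)}\bigr\|_{L^2\to L^2}
=O(h^{\beta-\eps})\qquad(h\to0).
\end{equation}
Then for every $\eps>0$, the surface $M$ has finitely many resonances with
$\Re s\geq\frac12-\beta+\eps$.
\end{fact}

The original is stated on the circle with chordal distance. In a
stereographic coordinate, that distance is $|x-y|$ times a function of $x$ and
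a function of $y$. These factors only multiply $\mathcal B_h$ by unimodular
functions on either side.

\subsection{Remaining notation}

Constants $c,C$ may depend on $\Gamma$, $k$ and parameters declared fixed.
They never depend on the maps $g_i$. The same applies to terms $o(n)$ and to
the meaning of ``large $n$''. Since $e_k=2k\delta-\min\{1,k\delta\}$, we have
\begin{equation}\label{eq:super}
e_l+e_{l'}\leq e_{l+l'},\qquad l,l'\geq0,\quad e_0:=0.
\end{equation}
Let $V\subseteq\R^{2k+1}$ consist of all $v=(s,a_1,\dots,a_k,b_1,\dots,b_k)$ with
$|s|\leq1$, $|a_i-1|\leq\frac1{10}$ and $|b_i|\leq\frac1{10}$. The corresponding
\emph{distorted sum} is
\[
F_v(\by):=s+\sum_{i=1}^k\psi_{a_i,b_i}(y_i),\qquad\by\in[-2,3]^k.
\]

\section{Main result and gap formula}

Assumption \ref{ass:model} is in force from now on.

\begin{thm}\label{thm:energy}
For $k\geq1$, $R\geq1$ and $\eps>0$ there is a constant $C$ with the following
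property. Let $g\in G$ and $0<r\leq1$. Let $A\subseteq[-R,R]$ be $r$-separated
and lie within distance $Rr$ of $g\Lambda$. Then
\[
T_k(A,Rr)\leq Cr^{-e_k-\eps},\qquad e_k=\max\{k\delta,\,2k\delta-1\}.
\]
The exponent $e_k$ cannot be lowered.
\end{thm}

\begin{cor}\label{cor:fourier}
For $k\geq1$, $\eps>0$ and $X\geq1$,
\[
\frac1X\int_{-X}^X|\widehat\mu(\xi)|^{2k}\,d\xi\leq CX^{-\min\{1,k\delta\}+\eps}.
\]
\end{cor}

For $k\leq1/\delta$, this is the bound that the Salem rate of decay
$|\xi|^{-\delta/2}$ would give.

\begin{thm}\label{thm:gap}
Define
\[
\tau(\delta):=\max_{l=2,3,\dots}\frac{\min\{1,2\delta\}+\min\{1,l\delta\}-1}{4l}.
\]
The uncertainty principle \eqref{eq:FUP} holds with
$\beta=\frac12-\delta+\tau(\delta)$. For every $\eps>0$, the surface $M$ has
only finitely many resonances with
\[
\Re s\geq\delta-\tau(\delta)+\eps.
\]
\end{thm}

\begin{rem}
If $\delta\geq1/2$, then $\tau(\delta)=1/8$. If $\delta\leq1/2$, the choices
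$l=2$ and $l=\lceil1/\delta\rceil$ give
\[
\delta-\tau(\delta)\leq\frac\delta2+\frac18,\qquad
\tau(\delta)\geq\frac{\delta}{2\lceil1/\delta\rceil}\geq\frac{\delta^2}{3}.
\]
The number of exceptional resonances depends on $M$, and we do not estimate it.
\end{rem}

\section{Proofs}\label{sec:proofs}

\subsection{Passing to a growth exponent}

Magnification maps blocks to blocks. So the largest energy of a block is
submultiplicative in the generation and has a growth exponent. The next lemma
is the mechanism behind this. We will use it whenever we combine two ranges of
scales.

\begin{lem}[Windows]\label{lem:window}
Let $p\leq m$ and $\nu=\int\nu_\iota\,d\mathfrak m(\iota)$. Suppose each
$\nu_\iota$ is supported within $C2^{-p}$ of a point $t(\iota)$ and
$\|\nu_\iota\|_m^2\leq S$. Then $\|\nu\|_m^2\leq C'S\,\|t\mathfrak m\|_p^2$.
\end{lem}

\begin{proof}
For an interval $I$ of generation $p$, let $\nu_I$ be the integral over
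$\{t(\iota)\in I\}$. Minkowski's inequality gives
$\|\nu_I\|_m^2\leq S\,(t\mathfrak m(I))^2$. Each interval of generation $m$ is
charged by boundedly many $\nu_I$.
\end{proof}

Apply this to $\Sigma[P]_{n+m}=\sum_Q\Sigma[P\cap Q]_{n+m}$, where $Q$ runs
through generation $n$. For any bounded subset $P$ of a product
$\prod_ig_i\Lambda$, we get
\begin{equation}\label{eq:sub}
E_{n+m}(P)\leq C\,E_n(P)\max_QE_m(P^Q)\leq C\,E_n(P)\,\cE_k(m).
\end{equation}
If such a set has diameter $O(2^{-p})$, it meets boundedly many cubes of
generation $p$. Hence $E_m(P)\leq C\cE_k(m-p)$ for $m\geq p$.

By \eqref{eq:sub} and Fekete's lemma, the limit
$\sigma_k:=\lim_n\frac1n\log_2\cE_k(n)$ exists. In particular,
\begin{equation}\label{eq:growth}
\cE_k(m)\leq2^{\sigma_km+o(n)}\qquad\text{uniformly for }0\leq m\leq3n.
\end{equation}
We want $\sigma_k\leq e_k$. For $k=1$, this is \eqref{eq:cover}. If it fails
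for some $k$, the least such $k$ satisfies the following.

\begin{assumption}[Excess energy]\label{ass:excess}
We have $k\geq2$ and $\sigma_l\leq e_l$ for all $1\leq l<k$. The exponent
$\sigma:=\sigma_k$ satisfies $\omega:=\sigma-e_k>0$.
\end{assumption}

\subsection{Averaging distortions along a fibre to beat the exponent}

Here is the main argument. Excess energy must come from sums with exponentially
many representations. After magnification, these representations are distorted
copies of boundedly many fixed sets. Their distortions are well separated
(Lemma \ref{lem:separation} below), and averaging over many distortions lowers
the energy (Lemma \ref{lem:nonlinear} below). The proofs of those lemmas do not
use the present subsection.

\begin{prop}[Core of the proof]\label{prop:core}
Assumption \ref{ass:excess} is contradictory.
\end{prop}

\begin{proof}
Let $Y$ be a block of order $k$ and let $n$ be large. For $t\in2^{-n}\Z$, the
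\emph{fibre} $\cC_t$ consists of the cubes of generation $n$ that meet $Y$ and
whose corner has coordinate sum $t$. Then
\[
\sum_t|\cC_t|\leq C2^{k\delta n},\qquad\sum_t|\cC_t|^2=E_n(Y)\leq\cE_k(n).
\]
The cubes of $\cC_t$ contribute to $\Sigma[Y]_{3n}$ only in $[t,t+k2^{-n})$.
These intervals overlap at most $k$ times, so
\begin{equation}\label{eq:fibres}
E_{3n}(Y)\leq k\sum_t\Bigl\|\sum_{Q\in\cC_t}\Sigma[Y^Q]_{2n}\Bigr\|_{2n}^2.
\end{equation}

First consider the fibres with $|\cC_t|\leq2^{\omega n/2}$. Since
$k\delta\leq\sigma-\omega$, they contribute at most
\[
C2^{\omega n/2}\,2^{k\delta n}\,\cE_k(2n)\leq2^{(3\sigma-\omega/2)n+o(n)}.
\]

Now let $|\cC_t|>2^{\omega n/2}$. Apply Lemma \ref{lem:separation} in each
coordinate. This splits $\cC_t$ into boundedly many classes. Each class $\cC$
comes with one set $Z=\prod_i(g_i^0\Lambda\cap[-1,2])$, and for $Q\in\cC$ the
block $Y^Q$ lies in the image of $Z$ under a map
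$(u_{s_i}\psi_{a_i,b_i})_{i\leq k}$. Put
\[
v(Q):=(s_1+\dots+s_k,a_1,\dots,a_k,b_1,\dots,b_k)\in V,\qquad
\theta:=\frac1{|\cC_t|}\sum_{Q\in\cC}\delta_{v(Q)}.
\]
Distinct cubes of $\cC$ differ in some coordinate $i$, and then their
parameters $b_i$ differ by at least $c2^{-n}$. So $\theta$ gives mass at most
$C2^{-\omega n/2}\leq2^{-\omega n/4}$ to each cube of generation $n$ in
$\R^{2k+1}$. Rounding and Lemma \ref{lem:nonlinear} give
\[
\Bigl\|\sum_{Q\in\cC}\Sigma[Y^Q]_{2n}\Bigr\|_{2n}^2
\leq C|\cC_t|^2\Bigl\|\int F_v[Z]_{2n}\,d\theta(v)\Bigr\|_{2n}^2
\leq C|\cC_t|^2\,2^{(2\sigma-\eps)n},
\]
where $\eps>0$ does not depend on $n$, $Y$ or $t$. These fibres therefore
contribute at most $C\cE_k(n)2^{(2\sigma-\eps)n}$ to \eqref{eq:fibres}.

Taking the supremum over $Y$, we obtain
$\cE_k(3n)\leq2^{(3\sigma-\min\{\eps,\omega/2\})n+o(n)}$.
This contradicts the definition of $\sigma$.
\end{proof}

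\begin{proof}[Proof of Theorem \ref{thm:energy} and Corollary \ref{cor:fourier}]
The proposition gives $\sigma_k\leq e_k$ for all $k$. Choose $n$ with
$2^{-n}\asymp r$. Assign to each point of $A$ an interval of generation $n$ that
contains a point of $g\Lambda$ at distance at most $Rr$. The assignment has
bounded multiplicity. Rounding gives $T_k(A,Rr)\leq C\cE_k(n)$, which proves the
upper bound. Optimality follows from the two lower bounds in the introduction.

For the corollary, majorize $1_{[-1,1]}$ by a nonnegative Schwartz function whose
Fourier transform is supported in $[-1,1]$. This shows
\begin{equation}\label{eq:majorant}
\frac1X\int_{-X}^X|\widehat\nu|^{2k}\leq
C\,\nu^{\otimes2k}\bigl\{|x_1+\dots+x_k-x_1'-\dots-x_k'|\leq1/X\bigr\}
\end{equation}
for every finite measure $\nu\geq0$. For $\nu=\mu$, the right side is at most
$CX^{-2k\delta}X^{e_k+\eps}$ by the theorem and the regularity of $\mu$.
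\end{proof}

\subsection{The distortion remembers the position}

Two magnifications at the same generation differ by a translation. If they had
almost the same distortion, then $\Gamma$ would contain an almost parabolic
element. This is the step that fails for self-similar sets.

For a dyadic interval $J$, let $L_J$ be the increasing affine map from $[0,1)$
onto $J$.

\begin{lem}\label{lem:separation}
Let $g\in G$ and $n\geq0$. The intervals $J\subseteq[0,1)$ of generation $n$ that
meet $g\Lambda$ can be split into at most $C$ classes as follows. For each class
there are $g^0\in G$ and numbers with $|s_J|,|a_J-1|,|b_J|\leq1/(10k)$ such that
\[
L_J^{-1}g\Lambda\cap[0,1)\subseteq u_{s_J}\psi_{a_J,b_J}\bigl(g^0\Lambda\cap[-1,2]\bigr),
\]
and $|b_J-b_{J'}|\geq c2^{-n}$ for distinct $J,J'$ in the class.
\end{lem}

\begin{proof}
If $L_J^{-1}g\Lambda\subseteq(-1,2)$ for some $J$, there are at most three
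intervals in total. Make each one a class, with $g^0=L_J^{-1}g$.

Otherwise, \eqref{eq:compact} gives $L_J^{-1}g\in\cK\Gamma$ for all $J$. Let $U$
consist of the maps $u_s\psi_{a,b}$ with $|s|,|a-1|,|b|<\eps_0$, for a small
$\eps_0\leq1/(10k)$. Cover $\cK$ by finitely many sets $Ug^0$. Assign each $J$ to
one $g^0$ such that
\[
L_J^{-1}g\in u_{s_J}\psi_{a_J,b_J}\,g^0\,\Gamma,\qquad u_{s_J}\psi_{a_J,b_J}\in U.
\]
The stated inclusion holds because the inverse of an element of $U$ maps $[0,1]$
into $[-1,2]$.

Let $J\neq J'$ be in one class, with parameters $(s,a,b)$ and $(s',a',b')$. We
have $L_{J'}^{-1}L_J=u_j$ for an integer $0<|j|<2^n$. Put $t:=j+s-s'$, so that
$0<|t|\leq2^n$. Comparing the two cosets gives
\[
\psi_{a',b'}^{-1}\,u_t\,\psi_{a,b}\in g^0\,\Gamma\,(g^0)^{-1}.
\]
This map moves $0$, so it is not the identity. By \eqref{eq:psi}, it is
conjugate to $\psi_{\tilde a,\tilde b}\,u_t$ with $\tilde a=a/a'$ and
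$\tilde b=(b-b')/a'$. The matrix of the latter is
\[
\tilde a^{-1/2}\begin{pmatrix}\tilde a&0\\-\tilde b&1\end{pmatrix}
\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad\text{with trace}\quad
\tilde a^{1/2}+\tilde a^{-1/2}-\tilde a^{-1/2}\,\tilde b\,t.
\]
Choose $\eps_0$ so small that always
$\tilde a^{1/2}+\tilde a^{-1/2}\leq2+c_\Gamma/2$. Then \eqref{eq:trace} forces
$|\tilde b\,t|\geq\tilde a^{1/2}c_\Gamma/2$, which is the assertion.
\end{proof}

\subsection{Averaging over translations flattens}

Assumption \ref{ass:excess} holds in this subsection and the next two. We first
treat averages of translates. The inverse theorem says that such an average can
keep its $L^2$ norm only if the measure is close to uniform at many scales. At
those scales the energy grows with exponent at most about $2k\delta-1$, which is
less than $\sigma$. The argument is modelled on \cite[Section 5]{Sh}.

\begin{lem}\label{lem:linear}
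Fix $\kappa>0$ and $C_0\geq1$. There is $\eps>0$ such that the following holds
for large $m$. Let $Y$ be a block of order $k$. Let $\eta$ be a measure on
$[-C_0,C_0]$ of mass at most $1$ with $\|\eta\|_m^2\leq2^{-\kappa m}$. Then
\[
\|\eta*\Sigma[Y]_m\|_m^2\leq2^{(\sigma-\eps)m}.
\]
\end{lem}

\begin{proof}
Write $\nu:=\Sigma[Y]_m$. Rounding $\eta$ down to $2^{-m}\Z$ changes neither
norm in the statement. If $\eta$ has mass at most $2^{-\kappa m/4}$, Young's
inequality and \eqref{eq:growth} suffice. So we may normalize $\eta$ to a
probability with $\|\eta\|_m^2\leq2^{-\kappa m/2}$.

Choose $\eps_1>0$ with $\omega(\kappa/2-\eps_1)>5\eps_1$. Take $D,\eps_2$ from
Fact \ref{fact:inverse}, with $D_0$ large in terms of $\eps_1$. Let
$0<\eps<\min\{\eps_1,\eps_2,\kappa/4\}$, and suppose the conclusion fails. Then
\begin{equation}\label{eq:fail}
\|\nu\|_m^2\geq\|\eta*\nu\|_m^2>2^{(\sigma-\eps)m}\geq2^{-2\eps m}\|\nu\|_m^2.
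\end{equation}
Identify $2^{-m}\Z$ with $\Z$. Choose the least $\ell$ with
$2^{\ell D}\geq8(k+C_0)2^m$. Then $\ell D=m+O_D(1)$, and reduction modulo
$2^{\ell D}$ is injective on the supports of $\nu$, $\eta$ and $\eta*\nu$. Fact
\ref{fact:inverse}, applied to the normalization of $\nu$, provides $A$, $R_j$
and $\cS$. We have $|A|=\prod_jR_j$ and
\[
\|\nu1_A\|_m^2\leq2\nu(A)^2/|A|.
\]

The number $\nu(A)$ counts the cubes of generation $m$ that meet $Y$ and have
corner sum in $A$. We estimate it by following their ancestors. Level $j$ of the
grid corresponds to generation $n_j:=m-(\ell-j)D$. Only boundedly many $n_j$ are
negative, and the first nonnegative one is less than $D$.

Let $Q$ be an ancestor of generation $n_j\geq0$. The interval $\Sigma Q$ meets at
most $k+1$ grid intervals of level $j$. Hence it meets at most $(k+1)R_j$
intervals of level $j+1$ that meet $A$. So the corner sums of the ancestors of
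generation $n_{j+1}$ inside $Q$ take at most $CR_j$ values. These ancestors
correspond to cubes of generation $D$ that meet the block $Y^Q$. By
Cauchy--Schwarz and by \eqref{eq:cover}, their number is at most
\[
\min\bigl\{(CR_j\,\cE_k(D))^{1/2},\ C2^{k\delta D}\bigr\}.
\]
Here $C$ does not depend on $D$. Multiplying over the levels,
\[
\frac{\nu(A)^2}{|A|}\leq C_D\prod_{j:\,n_j\geq0}
\min\Bigl\{C\cE_k(D),\ \frac{C2^{2k\delta D}}{R_j}\Bigr\}.
\]
If $D_0$ is large enough, every factor is at most $2^{(\sigma+\eps_1)D}$. The
factors with $j\in\cS$ are at most
$2^{(2k\delta-1+2\eps_1)D}\leq2^{(\sigma-\omega+2\eps_1)D}$. Part (3) of the fact
now gives
\[
\log_2\|\nu1_A\|_m^2\leq(\sigma+2\eps_1)m-\omega(\kappa/2-\eps_1)m+O_D(1).
\]
Part (1) and \eqref{eq:fail} bound the left side from below by
$(\sigma-\eps-2\eps_1)m-O_D(1)$. For large $m$, this contradicts the choice of
$\eps_1$ and $\eps$.
\end{proof}

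\subsection{Hypersurfaces carry too little energy}

Near a given point of $\R^k$, a small change of distortion acts on the sum as a
translation. That translation vanishes along a hypersurface, and there we gain
nothing. We show that the part of a block near a hypersurface has less than the
extremal energy. One linear constraint separates the coordinates into two
groups, to which the induction hypothesis applies.

\begin{lem}\label{lem:plane}
There is $c_1>0$ such that the following holds for fixed $C_0$ and large $m$.
Let $Y$ be a block of order $k$, let $z\in\R$, and let $\lambda\in\R^k$ satisfy
$\max_i|\lambda_i|=1$. Then
\[
P:=\{\by\in Y:|\lambda\cdot\by-z|\leq C_02^{-m}\}\quad\text{satisfies}\quad
E_m(P)\leq2^{(\sigma-c_1)m}.
\]
\end{lem}

\begin{proof}
We may assume $\lambda_1=1$. Put $\eps:=\min\{1/2,\omega/(4k)\}$, $m_0:=m$ and
$m_{j+1}:=\lfloor\eps m_j\rfloor$. One of the $k$ disjoint intervals
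$(2^{-m_j},2^{-m_{j+1}}]$, $0\leq j<k$, contains none of the numbers
$|\lambda_i-1|$, $2\leq i\leq k$. Let $p:=m_j$ for this $j$. Then
$p\geq\eps^km$ for large $m$. The indices split into a set $I\ni1$ and its
complement $I'$, with
\[
|\lambda_i-1|\leq2^{-p}\quad(i\in I),\qquad
2^{-\eps p}\leq|\lambda_i-1|\leq2\quad(i\in I').
\]
Write $Y=Y_I\times Y_{I'}$ and $\lambda'(\by):=\sum_{i\in I'}(\lambda_i-1)y_i$.

Let $\by$ be the corner of a cube of generation $p$ that meets $P$, and let
$\Sigma\by=t$. Then
\[
|\lambda'(\by)+t-z|\leq C2^{-p}.
\]
This condition involves only the coordinates in $I'$. Once those are chosen, the
coordinates in $I$ have a prescribed sum. They can be chosen in at most $N_I$
ways, where $N_I$ is the largest atom of $\Sigma[Y_I]_p$. Squaring and summing over
$t$,
\[
E_p(P)\leq C\,N_I^2\,\|\lambda'[Y_{I'}]_p\|_p^2.
\]
The last factor is $1$ if $I'$ is empty.

If $|I|=1$, then $N_I\leq1$. Otherwise write $Y_I$ as a product of blocks of
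orders $l,l'\geq1$. Both are less than $k$, even when $|I|=k$. Cauchy--Schwarz
gives $N_I^2\leq\cE_l(p)\cE_{l'}(p)$. In either case, Assumption
\ref{ass:excess} and \eqref{eq:super} yield $N_I^2\leq2^{e_{|I|}p+o(p)}$.

Next, dilate each coordinate $i\in I'$ by $\lambda_i-1$. This maps $Y_{I'}$ to a
bounded part of another product of M\"obius images of $\Lambda$. It merges at most
$C2^{k\eps p}$ cubes of generation $p$ into one. As $|I'|<k$, rounding gives
\[
\|\lambda'[Y_{I'}]_p\|_p^2\leq2^{(2k\eps+e_{|I'|})p+o(p)}.
\]
By \eqref{eq:super}, $E_p(P)\leq2^{(e_k+\omega/2)p+o(p)}=2^{(\sigma-\omega/2)p+o(p)}$.
Finally, \eqref{eq:sub} and \eqref{eq:growth} give
$E_m(P)\leq2^{\sigma m-\omega p/2+o(m)}$. Take $c_1:=\omega\eps^k/4$.
\end{proof}

\begin{lem}\label{lem:quadric}
There is $c_2>0$ such that the following holds for fixed $C_0$ and large $q$. Let
\[
W(\by)=\alpha_0+\sum_{i=1}^k(\alpha_iy_i+\alpha_i'y_i^2)
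\]
have largest coefficient of absolute value $1$. Suppose
$P\subseteq\prod_i(g_i\Lambda\cap[-C_0,C_0])$ and $|W|\leq C_02^{-q}$ on $P$. Then
$E_q(P)\leq2^{(\sigma-c_2)q}$.
\end{lem}

\begin{proof}
Cut $P$ into boundedly many unit cubes and translate each to $[0,1)^k$. This
changes the largest coefficient of $W$ by a bounded factor. After normalizing $W$
and enlarging $C_0$, we may assume $P$ lies in a block.

If all non-constant coefficients are smaller than $1/(4k)$, then $|W|\geq1/2$ and
$P$ is empty. So we may assume $\max\{|\alpha_1|,|\alpha_1'|\}\geq1/(4k)$. Put
$p:=\lfloor q/4\rfloor$. Let $P_0$ be the part of $P$ where
$|\alpha_1+2\alpha_1'y_1|\leq2^{-p}$, and $P_1:=P\setminus P_0$.

On $P_0$, the coordinate $y_1$ lies in an interval of length $C2^{-p}$. Lemma
\ref{lem:plane} with $\lambda=(1,0,\dots,0)$ gives
$E_p(P_0)\leq2^{(\sigma-c_1)p}$.

Let a cube $Q$ of generation $2p$ contain a point $\by^*\in P_1$. Taylor's formula
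shows
\[
|\nabla W(\by^*)\cdot(\by-\by^*)|\leq C2^{-4p},\qquad\by\in P_1\cap Q.
\]
Some component of $\nabla W(\by^*)$ exceeds $2^{-p}$ in absolute value. So $P_1^Q$
lies within $C2^{-p}$ of a hyperplane, and $E_p(P_1^Q)\leq2^{(\sigma-c_1)p}$. By
\eqref{eq:sub}, we get $E_{3p}(P_1)\leq C\cE_k(2p)2^{(\sigma-c_1)p}$.

Extend both estimates to generation $q$ with \eqref{eq:sub} and
\eqref{eq:growth}. The assertion follows with $c_2:=c_1/5$.
\end{proof}

\subsection{Averaging over distortions flattens}

We combine the last two subsections. A spread-out measure on $V$ must branch
within some short range of scales. In that range, its distortions act as
translations that depend on the location. Most locations see many different
translations, and the others lie near hypersurfaces.

\begin{lem}\label{lem:nonlinear}
For every $\kappa>0$ there is $\eps>0$ such that the following holds for large
$n$. Let $Z=\prod_i(g_i\Lambda\cap[-1,2])$. Let $\theta$ be a measure on $V$ of
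mass at most $1$ that gives mass at most $2^{-\kappa n}$ to each cube of
generation $n$. Then
\[
\Bigl\|\int F_v[Z]_{2n}\,d\theta(v)\Bigr\|_{2n}^2\leq2^{(2\sigma-\eps)n}.
\]
\end{lem}

\begin{proof}
We may assume $\kappa\leq1$. Abbreviate $\nu_m(\theta):=\int F_v[Z]_m\,d\theta(v)$.
For a cube $Q$ of generation $p\leq m$, the maps $\psi_{a_i,b_i}$ send $Z\cap Q$ to
a set of diameter $O(2^{-p})$ in another product of M\"obius images of $\Lambda$.
Rounding gives $\|F_v[Z\cap Q]_m\|_m^2\leq C\cE_k(m-p)$. Hence Lemma
\ref{lem:window} yields, for any measure $\theta'$ on $V$,
\begin{equation}\label{eq:mixture}
\|\nu_m(\theta')\|_m^2\leq C\,\|\nu_p(\theta')\|_p^2\,\cE_k(m-p),\qquad
\|\nu_m(\theta')\|_m^2\leq C\,\theta'(V)^2\,\cE_k(m).
\end{equation}

\emph{Step 1: choosing the scales.}
Put $q:=\lfloor\kappa n/(8k+8)\rfloor$ and $K:=\lceil n/q\rceil$. The number $K$
stays bounded as $n\to\infty$. Let $B_j(v)$ be the cube of generation $jq$ that
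contains $v$. The set $V$ meets at most $C2^{(4k+2)q}$ cubes of generation $2q$.
So the points with $\theta(B_2(v))<2^{-(4k+4)q}$ have total mass at most
$C2^{-2q}$. Their contribution is acceptable by the second bound in
\eqref{eq:mixture}.

Every other point satisfies
$\theta(B_K(v))\leq2^{-\kappa n}\leq2^{-\kappa n/2}\theta(B_2(v))$. Since
$Kq\leq2n$, there is an index $2\leq j<K$ with
\[
\theta(B_{j+1}(v))\leq2^{-\kappa q/4}\,\theta(B_j(v)).
\]
For each $j$ and each cube $B$ of generation $jq$ with $\theta(B)>0$, restrict
$\theta$ to the subcubes of generation $(j+1)q$ that satisfy this inequality, and
divide by $\theta(B)$. The resulting measures, with weights $\theta(B)$, dominate
the remaining part of $\theta$. The weights sum to at most $K$.

By Minkowski's inequality, it now suffices to treat one such measure $\theta'$. It
has mass at most $1$ and lives in one cube of generation $p$, where
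$2q\leq p\leq n$. It gives mass at most $2^{-\kappa q/4}$ to each cube of
generation $p+q$. Put $m:=p+2q\leq2n$. In view of \eqref{eq:mixture}, we only need
\begin{equation}\label{eq:goal}
\|\nu_m(\theta')\|_m^2\leq2^{\sigma m-\eps'q+o(n)}
\end{equation}
with some $\eps'>0$ independent of $n$.

\emph{Step 2: linearizing.}
Fix $v^0=(s^0,a^0,b^0)$ in the support of $\theta'$. Change coordinates by
$z_i:=\psi_{a_i^0,b_i^0}(y_i)$, and let $Z'$ be the image of $Z$. It is a bounded
part of a product of M\"obius images of $\Lambda$. By \eqref{eq:psi}, for $v$ in the
support of $\theta'$,
\begin{gather*}
F_v(\by)=s^0+\Sigma\bz+W_v(\bz)+O(2^{-2p}),\\
W_v(\bz):=s-s^0+\sum_{i=1}^k\frac{(a_i-a_i^0)z_i+(b_i-b_i^0)z_i^2}{a_i^0}.
\end{gather*}
The coefficients of $W_v$ are $O(2^{-p})$. The largest coefficient of
$W_v-W_{v'}$ is comparable to $|v-v'|$.

Let $Q$ run through the cubes of generation $p$ that meet $Z'$, and let $\bz_Q$ be
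the corner of $Q$. On $Q$ we have $W_v=W_v(\bz_Q)+O(2^{-2p})$. Let $\eta_Q$ be the
image of $\theta'$ under $v\mapsto W_v(\bz_Q)$. It is supported in
$[-C2^{-p},C2^{-p}]$. As $m\leq2p$, rounding gives
\begin{equation}\label{eq:linearized}
\|\nu_m(\theta')\|_m\leq C\Bigl\|\sum_Q\eta_Q*\Sigma[Z'\cap Q]_m\Bigr\|_m.
\end{equation}
Call $(v,v')$ a \emph{collision at $Q$} if
\[
|v-v'|\geq2^{-p-q}\quad\text{and}\quad|W_v(\bz_Q)-W_{v'}(\bz_Q)|\leq2^{-m}.
\]
Let $w(Q)$ be the $\theta'\otimes\theta'$-measure of the collisions at $Q$. The
pairs with $|v-v'|<2^{-p-q}$ have measure at most $C2^{-\kappa q/4}$, so
\[
\|\eta_Q\|_m^2\leq w(Q)+C2^{-\kappa q/4}.
\]
Put $\kappa_1:=\min\{\kappa,c_2\}/4$. We split \eqref{eq:linearized} according to
whether $w(Q)\leq2^{-\kappa_1q}$.

\emph{Step 3: cubes with few collisions.}
If $w(Q)\leq2^{-\kappa_1q}$, then $\|\eta_Q\|_m^2\leq2^{-2\kappa_1q/3}$ for large
$n$. Magnify by $2^p$ and apply Lemma \ref{lem:linear} at generation $2q$, with
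$\kappa_1/3$ in place of $\kappa$. For some $\eps''>0$,
\[
\|\eta_Q*\Sigma[Z'\cap Q]_m\|_m^2\leq2^{2(\sigma-\eps'')q}.
\]
By Lemma \ref{lem:window}, the sum over these cubes has squared norm at most
\[
C\cE_k(p)\,2^{2(\sigma-\eps'')q}\leq2^{\sigma m-2\eps''q+o(n)}.
\]

\emph{Step 4: cubes with many collisions.}
Let $\zeta:=\sum\delta_{\Sigma\bz_Q}$, summed over the cubes with
$w(Q)>2^{-\kappa_1q}$. By Lemma \ref{lem:window}, their part of
\eqref{eq:linearized} has squared norm at most $C\|\zeta\|_p^2\,\cE_k(2q)$.

Let $P_{v,v'}$ be the union of the sets $Z'\cap Q$ for which $(v,v')$ is a
collision at $Q$. Fubini's theorem gives
\[
\zeta\leq2^{\kappa_1q}\sum_Qw(Q)\,\delta_{\Sigma\bz_Q}
=2^{\kappa_1q}\iint\Sigma[P_{v,v'}]_p\,d\theta'(v)\,d\theta'(v').
\]
Suppose $P_{v,v'}$ is nonempty. Then the largest coefficient of $W_v-W_{v'}$ has
absolute value at least $c2^{-p-q}$. Divide by it. The resulting polynomial is
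$O(2^{-q})$ at the corners in question, and varies by $O(2^{-p})$ on each cube.
Thus it is $O(2^{-q})$ on $P_{v,v'}$. Lemma \ref{lem:quadric} and \eqref{eq:sub}
give
\[
E_p(P_{v,v'})\leq C\,2^{(\sigma-c_2)q}\,\cE_k(p-q).
\]
By Minkowski's inequality and $2\kappa_1\leq c_2/2$, the contribution of these
cubes is at most $2^{\sigma m-c_2q/2+o(n)}$. Together with Step 3, this proves
\eqref{eq:goal}.
\end{proof}

This completes the proof of Theorem \ref{thm:energy}.

\subsection{Factoring the oscillatory kernel to obtain the gap}

On squares of side $h^{1/2}$, the phase of $\mathcal B_h$ is linear up to a
bounded error. The frequencies lie in M\"obius images of $\Lambda$, as was
exploited in \cite{DZ}. We make two changes to that argument. The operator is
factored into two copies of the linearized one, as in the fast Fourier transform
and in the submultiplicativity argument of \cite{DJ17}. Each copy is then bounded
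by a standard fourth-moment inequality, which uses the energy of both the
frequencies and the positions.

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Fix $\chi$, $C_1$ and $\rho\in(1/2,1)$. Let $h$ be small, and put $N:=h^{-1/2}$ and
$H:=h^{\rho-1}$. For $x_0\in N^{-1}\Z$, define
\[
\Xi_{x_0}:=\{\xi\in[0,1):x_0+\xi/N\in\Lambda(C_1h^\rho)\}.
\]
Let $\mathcal N$ be the set of $x_0$ with $\Xi_{x_0}\neq\varnothing$. It lies within
$2/N$ of $\Lambda$. Choose $d>0$ such that $\chi(x,y)=0$ for $|x-y|\leq2d$. Only
pairs $x_0,y_0\in\mathcal N$ with $|x_0-y_0|\geq d$ matter, and all sums below are
restricted to them. Define $\cF_{x_0}:\ell^2(\mathcal N)\to L^2(\Xi_{x_0})$ by
\[
\cF_{x_0}\alpha\,(\xi):=\sum_{y_0}\alpha(y_0)\,e^{2iN\xi/(x_0-y_0)}.
\]

\emph{Step 1: the factorization.}
We claim
\begin{equation}\label{eq:factor}
\bigl\|1_{\Lambda(C_1h^\rho)}\mathcal B_h1_{\Lambda(C_1h^\rho)}\bigr\|
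\leq C\max_{x_0\in\mathcal N}\|\cF_{x_0}\|^2.
\end{equation}
Write $x=x_0+\xi/N$ and $y=y_0+\xi'/N$. Taylor's formula for $2N^2\log|x-y|$ gives
\[
|x-y|^{2i/h}\chi(x,y)=e^{2iN\xi/(x_0-y_0)}\,e^{2iN\xi'/(y_0-x_0)}\,\chi_{x_0,y_0}(\xi,\xi').
\]
Each derivative of $\chi_{x_0,y_0}$ is bounded on $[-1,2]^2$, uniformly in $h$,
$x_0$ and $y_0$. Multiply by a fixed cutoff that equals $1$ on $[0,1]^2$ and expand
in a Fourier series. On $[0,1]^2$,
\[
\chi_{x_0,y_0}(\xi,\xi')=\sum_{j\in\Z^2}\hat\chi_j(x_0,y_0)\,e^{ij_1\xi}e^{ij_2\xi'},
\qquad|\hat\chi_j(x_0,y_0)|\leq C(1+|j|)^{-3}.
\]
Represent $f$ by the family $f_{y_0}(\xi'):=f(y_0+\xi'/N)$, and the output in the
same way. This multiplies both $L^2$ norms by the same constant. The Jacobian
$1/N$ of the integral cancels the factor $h^{-1/2}$.

Apart from the unimodular factors $e^{ij_1\xi}$ and $e^{ij_2\xi'}$, the $j$-th term
is now a composition of three maps. The first applies the transpose of
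$\cF_{y_0}$ to $f_{y_0}$, for each $y_0$, and produces an element of
$\ell^2(\mathcal N\times\mathcal N)$. The second multiplies by
$\hat\chi_j(x_0,y_0)$. The third applies $\cF_{x_0}$ in the variable $y_0$, for each
$x_0$. The first and third maps are direct sums, so each has norm
$\max_{x_0}\|\cF_{x_0}\|$. Summing over $j$ proves \eqref{eq:factor}.

\emph{Step 2: the fourth moment.}
Fix $x_0$ and an integer $l\geq2$ that attains the maximum defining
$\tau(\delta)$. Put $\Xi:=\Xi_{x_0}$ and
\[
S(\xi):=\sum_{y_0}e^{2iN\xi/(x_0-y_0)},\qquad\varphi:=1_\Xi*1_{-\Xi}.
\]
The operator $\cF_{x_0}\cF_{x_0}^*$ has kernel $S(\xi-\xi')$. Its Hilbert--Schmidt
norm and H\"older's inequality give
\begin{equation}\label{eq:HS}
\|\cF_{x_0}\|^4\leq\int_{-1}^1\varphi\,|S|^2
\leq\|\varphi\|_1^{1-2/l}\,\|\varphi\|_2^{2/l}\Bigl(\int_{-1}^1|S|^{2l}\Bigr)^{1/l}.
\end{equation}

Let $g(y):=2/(x_0-y)$. The points $g(y_0)$ are bounded, $c/N$-separated, and within
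$C/N$ of $g\Lambda$. So \eqref{eq:majorant} and Theorem \ref{thm:energy} give
\[
\int_{-1}^1|S|^{2l}\leq CN^{e_l+\eps}.
\]

Let $A$ be a maximal $1/N$-separated subset of $N(\Lambda-x_0)\cap[-1,2]$. The set
$\Xi$ lies within $C_1H/N$ of $N(\Lambda-x_0)$. Hence it is covered by $O(H)$
translates of $A+[0,1/N]$. By \eqref{eq:cover} and Theorem \ref{thm:energy},
\[
\|\varphi\|_1\leq CH^2N^{2\delta-2},\qquad
\|\varphi\|_2^2\leq CH^4N^{-3}\,T_2(A,2/N)\leq CH^4N^{e_2-3+\eps}.
\]
Insert these bounds into \eqref{eq:HS}. Apart from a loss of at most $\eps$, the
exponent of $N$ is
\[
(2\delta-2)\Bigl(1-\frac2l\Bigr)+\frac{e_2-3+e_l}{l}=4\delta-2-4\tau(\delta).
\]
Thus $\|\cF_{x_0}\|^4\leq CH^2N^{4\delta-2-4\tau(\delta)+\eps}$, uniformly in
$x_0$. By \eqref{eq:factor}, the norm in \eqref{eq:FUP} is at most
\[
C\,h^{\rho-1}\,h^{1/2-\delta+\tau(\delta)-\eps/4}.
\]
For $\eps<1$, choose $\rho=1-\eps/2$. This proves \eqref{eq:FUP} with the stated
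$\beta$. If $\beta>0$, Fact \ref{fact:DZ} gives the assertion on resonances. If
$\beta\leq0$, then $\delta-\tau(\delta)\geq1/2$ and the assertion is classical.
\end{proof}

\section{Appendix: Examples}\label{sec:example}

Ahlfors regularity alone does not imply Theorem \ref{thm:energy}. Let $A$ consist
of the $2^n$ left endpoints at stage $n$ of the middle-third Cantor set, and let
$r=3^{-n}$. At each digit, the three possible sums have $1$, $2$ and $1$
representations. So $T_2(A,r)\geq6^n$, whereas $r^{-e_2}=(16/3)^n$. All pieces of
a given stage are translates of each other, and there is no analogue of Lemma
\ref{lem:separation}.

The table compares three positions $s_0$ for the essential spectral gap. Smaller
values are stronger.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|cccc}
\delta&1/4&1/3&1/2&3/5\\\hline
\text{classical}&1/4&1/3&1/2&1/2\\
\text{Theorem \ref{thm:gap}}&7/32&5/18&3/8&19/40\\
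\text{conjectured in \cite{JN}}&1/8&1/6&1/4&3/10
\end{array}
\]

\end{document}
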